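\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof: }}{\hfill$\square$\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1: }}{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\Large\bf Ferromagnetic Ordering of Energy Levels\\[4pt] in Two and More Dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}
Nachtergaele, Spitzer and Starr proved that the lowest energy of a ferromagnetic
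Heisenberg chain at total spin $S$ is strictly decreasing in $S$. On higher
dimensional boxes, this ordering has been known only for a fixed number of spins
next to the maximal one. We prove it for all $S$, with a gap of optimal order,
for the spin-1/2 model on all but finitely many rectangles in $\Z^2$, and on all
sufficiently flat or elongated boxes in $\Z^d$. On every three-dimensional box,
and on every torus in any dimension, we prove it for all $S$ above a constant
depending only on the dimension. For tori such a restriction is necessary. On
large boxes in any dimension the ordering holds whenever $S$ is a positive
fraction of the volume. The proof shows that a sequence of violations converges
to a harmonic map into the sphere, and then excludes these maps.

\section{Introduction}

Let $\Lambda$ be a finite connected graph with $V$ vertices, each carrying a spin
$\bS_x=\frac12\sigma_x$ of magnitude $1/2$. The ferromagnetic Heisenberg
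Hamiltonian is
\[
H=\sum_{\text{edges }\{x,y\}}h_{xy},\qquad
h_{xy}=\tfrac14-\bS_x\cdot\bS_y=\tfrac12(1-P_{xy}),
\]
where $P_{xy}$ exchanges the two spins. It commutes with $\bS=\sum_x\bS_x$. We
write $E(S)$ for its lowest eigenvalue at total spin $S$. Here $S$ always ranges
over the nonnegative numbers $V/2-n$ with $n=0,1,\dots$, and $n$ is the number of
spin deviates. \emph{Ferromagnetic ordering of energy levels} is the property
\begin{equation}\label{foel}
E(S)>E(S+1)\quad\text{for all } S<V/2 .
\end{equation}

Nachtergaele, Spitzer and Starr \cite{NSS1} proposed (\ref{foel}) as a
counterpart of the Lieb--Mattis theorem \cite{LM}, and proved it for open XXX and
XXZ chains. It was extended to chains of arbitrary spins in \cite{NS}. These
proofs apply the Perron--Frobenius theorem in a basis adapted to the linear order
of the sites. The property does not hold on all graphs: $E(0)<E(1)$ on the
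hexagon, and numerically on longer even rings \cite{SST,HST}.

Beyond chains, the known results concern the largest spins or lose a factor. The
theorem of Caputo, Liggett and Richthammer \cite{CLR} gives $E(V/2-1)\le E(S)$
for all $S<V/2$ on every graph. For cubes in $\Z^d$, the strongest ordering
result we know is that of \cite{NSS2}: if $n$ is fixed and the cube is large
enough, then $E(V/2-n)<E(S)$ for all $S<V/2-n$. Lower bounds on $E(V/2-n)$ that
are linear in $n$ were obtained for cubes in \cite{CGS} and for all graphs by
Alon \cite{Alon}, who also compares any two levels up to a factor $V^3$. Such
bounds do not order neighboring levels.

A \emph{box} is the set $\prod_{i=1}^d\{1,\dots,\ell_i\}$ with nearest-neighbor
edges, where $\ell:=\ell_1\ge\dots\ge\ell_d\ge1$. We put $\ell_3=1$ if $d\le2$.
A \emph{torus} is a box with $\ell_d\geq3$ and periodic boundary conditions.

\begin{theorem}\label{thm:all}
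For every $d$ there are $K,c>0$ such that, on every box with $\ell_1\ge K\ell_3$,
\[
E(S)-E(S+1)\ge c\,\ell^{-2}\quad\text{for all } S<V/2 .
\]
In particular, (\ref{foel}) holds on all but finitely many rectangles in $\Z^2$.
\end{theorem}

The order of the gap is optimal, since $E(V/2-1)-E(V/2)=1-\cos(\pi/\ell)$. The
next theorem has no condition on the shape.

\begin{theorem}\label{thm:most}
(a) For every $d$ there are $S_*,c>0$ such that on every torus, and for $d\le3$
on every box,
\begin{equation}\label{slope}
E(S)-E(S+1)\ge \frac{c\,S}{V\ell^{2}}\quad\text{for all } S_*\le S<V/2 .
\end{equation}
(b) For every $d$ and $\varepsilon>0$ there are $\ell_0,c>0$ such that the
inequality in (\ref{slope}) holds for $\varepsilon V\le S<V/2$ on every box with
$\ell\ge\ell_0$.
\end{theorem}

Thus the violation found on rings can involve only a bounded number of the lowest
spins, whatever the size of the torus.

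The method does not use the Perron--Frobenius theorem. A violation produces a
local minimum of a slightly tilted version of $S\mapsto E(S)$. The corresponding
eigenvector behaves like a ground state under perturbations that change the total
spin by a bounded amount. At a low density of spin deviates this is impossible,
because one can remove a magnon. At a positive density, the magnetization
converges to a nonconstant harmonic map into the sphere. We then show that no
harmonic map has the properties that this limit inherits. The argument is by
compactness, so the constants are not explicit.

\section{Definition of the Classical Model}\label{sec:def}

We work along a sequence of boxes, or of tori, with $d$ fixed and
$\ell\to\infty$. We suppress its index and pass to subsequences freely. Assume
that $\ell_i/\ell\to a_i$, where $1=a_1\ge\dots\ge a_r>0$ and $a_i=0$ for $i>r$.
Let $\Omega=\prod_{i\le r}(0,a_i)$. Integrals over $\Omega$ are normalized to
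total mass one.

For tori, let $\T$ be $\Omega$ with opposite faces identified. For boxes, let
$\T=\prod_{i\le r}\R/2a_i\Z$, and extend functions on $\Omega$ to $\T$ evenly in
each variable. In both cases ``smooth'' and ``$H^1$'' refer to the function on
$\T$. To a site $x$ we assign the point
$\hat x=(a_i(x_i-\frac12)/\ell_i)_{i\le r}$, and we write $f_x=f(\hat x)$.

Let $(\phi_j)_{j\geq 0}$, with $\phi_0=1$, be the orthonormal basis of
$L^2(\Omega)$ made of products of cosines for boxes, and of sines and cosines for
tori. For fixed $j\ne0$ and large $\ell$, the function $x\mapsto(\phi_j)_x$ is an
eigenfunction of the Laplacian $(\Delta f)_x=\frac12\sum_{y\sim x}(f_x-f_y)$,
with eigenvalue of order $\ell^{-2}$.

For $w\in H^1(\Omega,\mathbb S^2)$ and $0\le\mu<1$, put
\[
\D(w)=\int|\nabla w|^2,\qquad \bar w=\int w,\qquad
\E(\mu)=\inf\{\D(w):|\bar w|\le\mu\}.
\]
We call $w$ \emph{harmonic} if
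\begin{equation}\label{harm}
J_w(\xi):=\int\sum_i\partial_i\xi\cdot(w\times\partial_iw)=0
\end{equation}
for all smooth $\xi:\Omega\to\R^3$, and hence for all $\xi\in H^1(\Omega,\R^3)$.
A \emph{tangent field} is a $v\in H^1\cap L^\infty$ with $v\cdot w=0$. It has the
form $\xi\times w$ with $\xi=w\times v$. Therefore (\ref{harm}) is equivalent to
\begin{equation}\label{EL}
\int\nabla w\cdot\nabla v=\int|\nabla w|^2\,w\cdot v
\quad\text{for all } v\in H^1\cap L^\infty .
\end{equation}
For boxes this includes the Neumann condition. Averaging test functions over
reflections shows that $w$ is then weakly harmonic on $\T$.

If $w$ is harmonic and $v$ is tangent, then along the normalization of $w+sv$, or
along $e^{s\xi\times}w$ with $v=\xi\times w$, the energy is
$\D(w)+s^2Q_w(v)+o(s^2)$, where
\[
Q_w(v)=\int|\nabla v|^2-|\nabla w|^2|v|^2 .
\]
We call $w$ \emph{stable} if $Q_w(v)\ge0$ for all tangent fields $v$.

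On the quantum side, for smooth $f$ and $\xi$ define the collective spins
\[
M(f)=\frac1V\sum_xf_x\sigma_x,\qquad Z(\xi)=\frac1V\sum_x\xi_x\cdot\sigma_x .
\]
A \emph{polynomial} $A$ is a fixed noncommutative polynomial in finitely many
$Z(\xi)$. Its \emph{symbol} $A(w)$ is obtained by replacing $Z(\xi)$ with
$\int\xi\cdot w$. A component of a vector operator changes the total spin by at
most one, so a polynomial changes it by at most its degree. A bounded sequence of
vectors $\chi$ has \emph{low energy} if $\ip\chi{H\chi}=O(V\ell^{-2})$.

\begin{proposition}\label{prop:limit}
Let $\psi$ be unit vectors of low energy and total spin $S$, with $2S/V\to m$.
Along a subsequence there is a random map $w\in H^1(\Omega,\mathbb S^2)$ such that
$\ip\psi{A\psi}\to\Ex A(w)$ for every polynomial $A$. Moreover $|\bar w|=m$ almost
surely, and
\[
\Ex\,\D(w)\le8\limsup\ell^2V^{-1}\ip\psi{H\psi}.
\]
\end{proposition}

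We call $w$ the \emph{limit field}. The proposition is proved in
Section~\ref{sec:limit}.

\section{Reduction to Harmonic Maps}

Put
\[
D(S)=E(S)-E(S+1),\qquad \gamma=\frac1{V\ell^2},\qquad
F_\beta(S)=E(S)+\beta\gamma S(S+1).
\]
We deduce the theorems from five statements, proved in the later sections. The
first two describe local minima.

\begin{proposition}\label{prop:first}
Suppose that $S<V/2$, that $2S/V\to m$, and that
\begin{equation}\label{crit}
E(S)=\min_{S'\le S}E(S'),\qquad D(S)\le\delta\ell^{-2},\qquad 0\le\delta\to0 .
\end{equation}
Let $\psi$ be a normalized highest weight eigenvector of spin $S$ and energy
$E(S)$. Then $\psi$ has low energy, $m<1$, and the limit field is almost surely
harmonic.
\end{proposition}

\begin{proposition}\label{prop:second}
Suppose in addition that $F_\beta(S')\ge F_\beta(S)$ for $|S'-S|\le\theta$, where
$\beta\to0$ and $\theta\to\infty$. Then the limit field is almost surely stable.
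\end{proposition}

The next two compare neighboring spins, and quantum with classical energies.

\begin{lemma}\label{lem:step}
Given $C_0,\rho>0$, there is $C$ such that the following holds far enough along
the sequence. If $C\le S\le(\frac12-\rho)V$ and $E(S)\le C_0V\ell^{-2}$, then
$D(S-1)\le C\ell^{-2}$. If also $D(S-1)\ge0$, then
\[
D(S)\ge(1-C/S)\,D(S-1)-C\gamma .
\]
\end{lemma}

\begin{lemma}\label{lem:upper}
If $S_0\to\infty$, $2S_0/V\to m_0$, $0\le \mu\le m_0$ and $\mu<1$, then
\[
\min_{S\le S_0}E(S)\le\big(\tfrac18\E(\mu)+o(1)\big)V\ell^{-2}.
\]
\end{lemma}

The last statement is purely classical.

\begin{proposition}\label{prop:rigid}
(a) For boxes with $r\le2$, every harmonic map is constant.

(b) For $0<\mu<1$, no minimizer for $\E(\mu)$ is harmonic.

(c) For tori, and for boxes with $r\le3$, no minimizer for $\E(0)$ is both
harmonic and stable.
\end{proposition}

\begin{proofof}{Theorem \ref{thm:all}}
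If the theorem fails, there are boxes with $\ell_1/\ell_3\to\infty$ and spins
$S_0$ with $D(S_0)\le\delta\ell^{-2}$, where $0<\delta\to0$. Then $r\le2$. Let
$S_1$ minimize $E(S)+\delta\ell^{-2}S$ over $S\le S_0$. This function does not
decrease from $S_1$ to $S_1+1$, even if $S_1=S_0$. Hence $S_1$ satisfies
(\ref{crit}). Proposition~\ref{prop:first} gives a harmonic map with
$|\bar w|<1$, contradicting Proposition~\ref{prop:rigid}(a).
\end{proofof}

\begin{proofof}{Theorem \ref{thm:most}}
If the theorem fails, there is a sequence with $S_0\to\infty$ and
$D(S_0)\le\delta\gamma S_0$, where $0<\delta\to0$. We may assume that
$2S_0/V\to m_0$. In case (b) we have $m_0>0$. Choose $\beta\to0$ with
$\beta/\delta\to\infty$ and $\beta S_0\to\infty$. Then
$F_\beta(S_0)\le F_\beta(S_0+1)$.

Let $S_1$ minimize $F_\beta$ over $S\le S_0$. As before, $S_1$ satisfies
(\ref{crit}), with $\beta$ in place of $\delta$. Thus $E(S_1)=O(V\ell^{-2})$, and
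we may assume that $2S_1/V\to m<1$.

We claim that $S_0-S_1\to\infty$. Otherwise the difference is constant along a
subsequence. Minimality gives $D(S_1-1)\ge2\beta\gamma S_1$. Apply
Lemma~\ref{lem:step} successively at $S=S_1,\dots,S_0$. Since
$\beta S_1\to\infty$, the differences remain positive, so the energies remain
below $E(S_1)$. We obtain $D(S_0)\ge\beta\gamma S_0$, a contradiction.

Proposition~\ref{prop:second} therefore applies, and the limit field at spin
$S_1$ is harmonic and stable. Choose $\mu<1$ with $m\le\mu\le m_0$, taking
$\mu>0$ if $m_0>0$. We have
$E(S_1)\le\min_{S\le S_0}E(S)+o(V\ell^{-2})$. By Proposition~\ref{prop:limit} and
Lemma~\ref{lem:upper}, $\Ex\,\D(w)\le\E(\mu)$. Since $|\bar w|=m\le\mu$, the map
$w$ is almost surely a minimizer for $\E(\mu)$. This contradicts
Proposition~\ref{prop:rigid}(b) if $m_0>0$, and Proposition~\ref{prop:rigid}(c)
if $m_0=0$.
\end{proofof}

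\section{The Classical Limit}\label{sec:limit}

The operator $h_{xy}$ projects on the singlet of $x$ and $y$. We set $h_{xx}=0$.
For any three sites,
\begin{equation}\label{tri}
\|h_{xz}\chi\|\le\|h_{xy}\chi\|+\|h_{yz}\chi\| .
\end{equation}
Indeed, the three projections vanish on spin $3/2$. On the two-dimensional
multiplicity space of spin $1/2$, they project on unit vectors of which the first
is the sum of the other two. This is a simple case of the octopus inequality
\cite{CLR}.

Call an operator $O$ \emph{odd} in $x,y$ if $P_{xy}OP_{xy}=-O$. Then
$O=h_{xy}O+Oh_{xy}$, so
\begin{equation}\label{odd}
|\ip\chi{O\chi'}|\le\|h_{xy}\chi\|\,\|O\chi'\|+\|O^*\chi\|\,\|h_{xy}\chi'\| .
\end{equation}
This applies to the components of $\sigma_x-\sigma_y$ and
$\sigma_x\times\sigma_y$. For low energy vectors, the sum of $\|h_{xy}\chi\|$
over all edges is $O(V/\ell)$.

For tori, let $T=\Lambda$ and let $p$ be the identity. For boxes, let
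$T=\prod_i\Z/2\ell_i\Z$ and let $p:T\to\Lambda$ be the folding map, which
identifies $x_i$ with $1-x_i$. Let $H_i$ be the part of $H$ on edges in direction
$i$. Applying (\ref{tri}) along a lattice path, and then Minkowski's inequality,
gives for $s\in\Z^d$
\begin{equation}\label{path}
\Big(\frac1{|T|}\sum_{x\in T}\|h_{p(x)p(x+s)}\chi\|^2\Big)^{1/2}
\le\sum_i|s_i|\Big(\frac{\ip\chi{H_i\chi}}V\Big)^{1/2}.
\end{equation}

Let $\kappa^N$ be the product Fej\'er kernel of order $N$ on $\T$, and let
$\epsilon_N^2$ be its second moment, so that $\epsilon_N\to0$. On $\Omega$,
convolution with $\kappa^N$ has a nonnegative kernel
$\sum_j\kappa_j\phi_j(u)\phi_j(u')$, a finite sum with $0\le\kappa_j\le1$. For
large $\ell$ the matrix
\[
k(x,z)=V^{-1}\sum_j\kappa_j(\phi_j)_x(\phi_j)_z
\]
is symmetric and stochastic. It is the law of $p(x+s)$ for a random shift $s$
which has the rescaled Fej\'er law in the first $r$ directions and is uniform in
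the others. Since $\ell_i=o(\ell)$ for $i>r$, (\ref{path}) yields
\begin{equation}\label{fejer}
\sum_{x,z}k(x,z)\|h_{xz}\chi\|^2\le(\epsilon_N^2+o(1))\,\ell^2\ip\chi{H\chi}.
\end{equation}

\begin{proofof}{Proposition \ref{prop:limit}}
We use coherent states, as in \cite{Lieb}. Draw unit vectors $(\nu_x)$ with
density $\ip\psi{\bigotimes_x(1+\nu_x\cdot\sigma_x)\psi}$ relative to the uniform
probability measure. At distinct sites, the moments of the $3\nu_x$ equal those
of the $\sigma_x$. Form the step function on $\Omega$ whose value on the cell
centered at $\hat x$ is the average of $3\nu_z$ over the sites with
$\hat z=\hat x$.

These functions lie in a weakly compact metrizable subset of $L^2$. Along a
subsequence they converge in law to a random field $w$. Coinciding sites
contribute $O(1/V)$ to a polynomial, so $\ip\psi{A\psi}\to\Ex A(w)$.

For $f\ge0$ and a unit vector $b$ we have $\|b\cdot M(f)\|\le\int f+o(1)$.
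Taking high moments gives $|w|\le1$. Since $\psi$ is an eigenvector of
$M(1)\cdot M(1)$ with eigenvalue $4S(S+1)/V^2$, we get $|\bar w|=m$.

We may assume that $\ell^2V^{-1}\ip\psi{H_i\psi}\to\eta_i$. Average the square of
(\ref{path}) against a nonnegative trigonometric polynomial in the rescaled
shift, and use $4h_{xz}=1-\sigma_x\cdot\sigma_z$ for $x\neq z$. In the limit we
obtain
\[
\Ex\int\big(1-w(u)\cdot w(u+s)\big)\,du
\le4\Big(\sum_{i\le r}|s_i|\sqrt{\eta_i}\Big)^2 ,
\]
first after averaging over $s$, and then for each $s$ by continuity. The integral
here is the normalized one on $\T$. Taking $s=0$ shows that $|w|=1$. Taking
$s\to0$ along the $i$th axis shows that $\Ex\int|\partial_iw|^2\le8\eta_i$.
\end{proofof}

Next we record some commutators. From
$[Z(\xi),\sigma_x]=-2iV^{-1}\xi_x\times\sigma_x$ we find
$V[Z(\xi),Z(\xi')]=2iZ(\xi\times\xi')$ and
\begin{align}
\ell^2[H,Z(\xi)]&=\frac{i\ell^2}{2V}\sum(\xi_y-\xi_x)\cdot(\sigma_x\times\sigma_y),
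\label{comm1}\\
\gamma^{-1}[Z(\xi'),[H,Z(\xi)]]&=\frac{\ell^2}V\sum(\xi_y-\xi_x)\cdot
\big\{\xi'_x\times(\sigma_x\times\sigma_y)\nonumber\\
&\hspace{3.8cm}+\sigma_x\times((\xi'_y-\xi'_x)\times\sigma_y)\big\}.\label{comm2}
\end{align}
Both sums run over the edges $\{x,y\}$ with $y=x+e_i$ and $i\le r$.

For an edge and a polynomial $A$ we have $\|[h_{xy},A]\|=O(1/(V\ell))$. Hence
$A\chi$ has low energy whenever $\chi$ does. For such $\chi$,
\begin{equation}\label{bounds}
\|[H,A]\chi\|=O(\ell^{-2}),\qquad
\ip\chi{[Z(\xi'),[H,Z(\xi)]]\chi}=O(\gamma).
\end{equation}
The second bound follows from (\ref{comm2}) and (\ref{odd}). For the first, the
Leibniz rule reduces us to $A=Z(\xi)$. Since $\sigma_x-\sigma_y$ is odd,
\[
[H,Z(\xi)]=\frac1V\sum_x(\Delta\xi)_x\cdot\sigma_x
-\frac1V\sum(\xi_x-\xi_y)\cdot(\sigma_x-\sigma_y)h_{xy}.
\]
Here $\Delta\xi=O(\ell^{-2})$, because $\xi$ is smooth on $\T$. The second sum,
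applied to $\chi$, is $O(\ell^{-2})$ as well. The constants in (\ref{bounds})
depend on $\chi$ only through the bounds on its norm and energy.

The operators (\ref{comm1}) and (\ref{comm2}) are not polynomials. The following
lemma shows that they nevertheless have the expected limits.

\begin{lemma}\label{lem:replace}
Let $\psi$ and $w$ be as in Proposition~\ref{prop:limit}, and let $A,B$ be
polynomials. Fix $i\le r$, and let the sums run over edges with $y=x+e_i$. For
smooth $f$ and components $a,a'$,
\begin{equation}\label{rep1}
\Big\langle A\psi,\frac1V\sum f_x\sigma^a_x\sigma^{a'}_y\,B\psi\Big\rangle\to
\Ex\Big[\overline{A(w)}B(w)\int f\,w^aw^{a'}\Big].
\end{equation}
Let $g$ be smooth on $\T$ and, for boxes, odd in $u_i$ and even in the other
variables. Then
\begin{equation}\label{rep2}
\Big\langle A\psi,\frac\ell V\sum g_x\,\sigma_x\times\sigma_y\,B\psi\Big\rangle\to
\Ex\Big[\overline{A(w)}B(w)\int g\,w\times\partial_iw\Big].
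\end{equation}
The limits are unchanged if $f_x$ and $g_x$ are perturbed uniformly by $o(1)$.
\end{lemma}

\begin{proof}
Put $\chi=A\psi$ and $\chi'=B\psi$. The last assertion is clear for (\ref{rep1}),
and follows from (\ref{odd}) for (\ref{rep2}).

In (\ref{rep1}), replace $\sigma_y$ by $\sum_zk(y,z)\sigma_z$. For $z\ne x,y$ the
operator $\sigma_x^a(\sigma_y^{a'}-\sigma_z^{a'})$ is odd in $y,z$. By
(\ref{odd}) and (\ref{fejer}), the error is $O(\epsilon_N)+o(1)$. Up to $o(1)$,
the new operator is a polynomial with symbol $\int f\,w^a(\kappa^N*w)^{a'}$. Let
$\ell\to\infty$ and then $N\to\infty$.

In (\ref{rep2}), replace $\sigma_x\times\sigma_y$ by
$\sum_zk(x,z)\,\sigma_z\times(\sigma_y-\sigma_x)$. The difference is
$\sum_zk(x,z)O_z$, where
\[
O_z=\sigma_x\times\sigma_y-\sigma_z\times(\sigma_y-\sigma_x).
\]
For $z\ne x,y$ we have
$O_z=\sigma_x\times\sigma_y+\sigma_y\times\sigma_z+\sigma_z\times\sigma_x$. Its
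components are self-adjoint and odd in each pair of the three sites. They
therefore map symmetric vectors to totally antisymmetric ones, and three spins
$1/2$ have no nonzero vector of the latter kind. Thus $O_z$ vanishes on
$\ker h_{xy}\cap\ker h_{xz}$, and
\[
\|O_z\chi\|\le C(\|h_{xy}\chi\|+\|h_{xz}\chi\|).
\]
Insert this in (\ref{odd}), and use the Cauchy--Schwarz inequality and
(\ref{fejer}). The terms with $z\ne x,y$ contribute at most
\[
\frac{C\ell}V\Big[V\ell^{-2}+(V\ell^{-2})^{1/2}
\big((\epsilon_N^2+o(1))V\big)^{1/2}\Big]=O(\epsilon_N)+o(1).
\]
For the other two terms, note that $O_x+O_y$ is odd in $x,y$. For fixed $N$ we
have $k(x,x)=O(1/V)$ and $k(x,y)-k(x,x)=O(1/(V\ell))$. By (\ref{odd}), these
terms contribute $O(1/V)$.

Now sum by parts. For boxes the boundary terms are $O(1/\ell)$, since $g$
vanishes on the faces normal to $e_i$. Up to $o(1)$ in norm, the new operator is
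\begin{equation}\label{smeared}
-\sum_j\kappa_j\,M(\phi_j)\times M(\partial_i(g\phi_j)),
\end{equation}
whose symbol is $\int g\,(\kappa^N*w)\times\partial_iw$. This symbol is bounded
by $C\D(w)^{1/2}$. By dominated convergence it tends to
$\int g\,w\times\partial_iw$ in mean square as $N\to\infty$.
\end{proof}

\section{Trial States}

The first trial state below is the Bloch wall of Dhar and Shastry \cite{DS}. The
second is the singlet part of a helix.

\begin{lemma}\label{lem:trial}
With $n=V/2-S$, we have $\min_{S'\le S}E(S')\le Cn\ell^{-2}$.
\end{lemma}

\begin{proof}
Label the sites $0,\dots,V-1$ lexicographically, with $x_1$ the leading
coordinate. Modulo $V$, and also modulo $V+1$, the labels of neighbors differ by
at most $2V/\ell$.

Suppose that $1\le n\le V/4$, and put $\omega_x=e^{2\pi ix/V}$. Let $\chi$ be the
unit vector whose amplitude on the configuration with down spins at $X$, where
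$|X|=n$, is proportional to $\prod_{x\in X}\omega_x$. Counting configurations,
and using $\sum_x\omega_x=0$, gives
\[
\ip\chi{h_{xy}\chi}=\frac{|\omega_x-\omega_y|^2}2\,\frac{n(V-n)}{V(V-1)},\qquad
\|S^+\chi\|^2=\frac{n(n-1)}{V-1}\le\frac V{16}.
\]
Thus $\ip\chi{H\chi}\le Cn\ell^{-2}$. On the components of $\chi$ with spin larger
than $S$ we have $S^-S^+\ge V-2n+2>V/2$. Their total weight is therefore at most
$1/8$, and projecting on spin $S$ proves the bound.

For $n>V/4$ it suffices to find a vector of minimal spin and low energy. If $V$
is odd, add an uncoupled site with label $V$. A singlet of the enlarged system
has spin $1/2$ on $\Lambda$. Let $V'$ be the resulting even number of sites, and
let $\chi$ be the product state with directions
\[
\nu_x=(\cos(2\pi x/V'),\sin(2\pi x/V'),0).
\]
The projection $\Pi$ on singlets is the Haar average of $U^{\otimes V'}$ over
$U=\alpha_0+i\alpha\cdot\sigma\in\mathrm{SU}(2)$. Since $h_{xy}(U\otimes U)=h_{xy}$,
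\begin{align*}
\|\Pi\chi\|^2&=\int\prod_z(\alpha_0+i\alpha\cdot\nu_z)\,dU,\\
\|h_{xy}\Pi\chi\|^2&=\frac{|\nu_x-\nu_y|^2}8
\int\prod_{z\ne x,y}(\alpha_0+i\alpha\cdot\nu_z)\,dU .
\end{align*}
The directions come in antipodal pairs, and
$|\alpha_0+i\alpha\cdot\nu_z|^2=1-|\alpha\times\nu_z|^2$. The first integrand is
thus at least $(1-|\alpha|^2)^{V'/2}$, and its integral is at least $cV^{-3/2}$.

For $V'\geq4$ we have $\sum_z|\alpha\times\nu_z|^2\ge V'|\alpha|^2/2$. The second
integrand therefore has modulus at most $e^{1-V'|\alpha|^2/4}$, and its integral
is at most $CV^{-3/2}$. So each edge contributes $O(\ell^{-2})$ to the energy of
the normalized vector $\Pi\chi$.
\end{proof}

\begin{proofof}{Lemma \ref{lem:upper}}
We use Lemma~\ref{lem:step}, whose proof below does not depend on the present
lemma. Fix $w$ with $|\bar w|\le\mu$. Let $s$ be uniform in the lattice cell
centered at the origin, and consider the mixture of the product states with
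directions $\nu_x=w(\hat x+s)$.

An edge has energy $\frac18|\nu_x-\nu_y|^2$. By the standard bound on difference
quotients, the mean energy is at most $(\frac18\D(w)+o(1))V\ell^{-2}$. The average
$V^{-1}\sum_x\nu_x$ tends to $\bar w$ in mean square over $s$, and $M(1)$ has
variance $O(1/V)$ in a product state. Hence $2S/V$ tends to $|\bar w|$ in
probability. Since $H\ge0$ commutes with the total spin, there is a spin $S'$
with
\[
2S'/V\to|\bar w|,\qquad E(S')\le(\tfrac18\D(w)+o(1))V\ell^{-2}.
\]
If $S'\le S_0$ we are done. Otherwise $S'-S_0=o(V)$, and we descend from $S'$ to
$S_0$ by the first bound of Lemma~\ref{lem:step}, with $C_0=\frac18\D(w)+1$. Each
step costs $O(\ell^{-2})$. The total cost is $o(V\ell^{-2})$, so the energy stays
below $C_0V\ell^{-2}$ throughout. Finally, take the infimum over $w$.
\end{proofof}

\section{Local Minima of the Energy}

The proofs in this section are variants of the single mode approximation, which
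was applied to the ring in \cite{HST}. They use the identity
\begin{equation}\label{double}
\ip{X\psi}{(H-E)X\psi}+\ip{X^*\psi}{(H-E)X^*\psi}=\ip\psi{[X^*,[H,X]]\psi},
\end{equation}
valid whenever $H\psi=E\psi$.

\medskip
\begin{proofof}{Proposition \ref{prop:first}}
Write $E=E(S)$ and $n=V/2-S\ge1$. By Lemma~\ref{lem:trial} and (\ref{crit}),
$E\le Cn\ell^{-2}$. In particular $\psi$ has low energy.

\emph{Step 1: $m<1$.} Suppose instead that $n/V\to0$. Put $n_x=\frac12-S^3_x$ and
$A_j=V^{-1/2}\sum_x(\phi_j)_xS_x^+$. For $x\ne z$,
\[
h_{xz}=\tfrac12(n_x+n_z)-n_xn_z-\tfrac12(S_x^-S_z^++S_z^-S_x^+).
\]
Sum this against $k(x,z)$ and use (\ref{fejer}). This gives
\[
\sum_j\kappa_j\|A_j\psi\|^2\ge n-C_N\frac{n^2}V-(\epsilon_N^2+o(1))\ell^2E
\ge\frac n2
\]
for a sufficiently large fixed $N$ and large $\ell$. As $A_0\psi=0$, along a
subsequence there is a fixed $j\ne0$ such that $\chi=A_j\psi$ satisfies
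$\|\chi\|^2\ge cn$. The operator $A_j$ commutes with $S^+$, so $\chi$ is a highest
weight vector of spin $S+1$.

Let $\lambda\ge c\ell^{-2}$ be the eigenvalue of $\phi_j$ for $\Delta$. A two-site
computation gives
\[
[H,A_j]=-\lambda A_j+V^{-1/2}\sum_{\text{edges}}\big((\phi_j)_x-(\phi_j)_y\big)R_{xy},
\qquad R_{xy}=S_x^+n_y-n_xS_y^+ .
\]
The operator $R_{xy}$ maps two down spins to $\sqrt2$ times the singlet, and
annihilates the other basis vectors. Thus $R_{xy}=h_{xy}R_{xy}n_xn_y$. Moreover,
$\sum_{\text{edges}}n_xn_y\le dn$ on the $n$-magnon space.

Let $E'=\ip\chi{H\chi}/\|\chi\|^2$. The Cauchy--Schwarz inequality yields
\[
E'\le E-\lambda+\frac{C}{\ell\sqrt V}\,\frac{\sqrt{E'}\sqrt n}{\|\chi\|}
\le E-\lambda+\frac C\ell\sqrt{\frac{E'}V}.
\]
This first implies $E'\le Cn\ell^{-2}$, and then
$E'\le E-\lambda+o(\ell^{-2})$. Since $E(S+1)\le E'$, we contradict (\ref{crit}).

\emph{Step 2: the limit is harmonic.} By (\ref{crit}), the operator
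$G=H-E+\delta\ell^{-2}$ is nonnegative on spins at most $S+1$. Let $X=Z(fb)$ with
$f$ smooth and $b\in\R^3$. Let $Y$ be a polynomial that is a component of a
vector operator. Both $X\psi$ and $Y\psi$ lie in the subspace where $G\ge0$. By
(\ref{bounds}) and (\ref{double}),
\[
|\ip{Y\psi}{GX\psi}|^2\le\ip{Y\psi}{GY\psi}\ip{X\psi}{GX\psi}
\le C\ell^{-2}(\gamma+\delta\ell^{-2})=o(\ell^{-4}).
\]
Now $GX\psi=[H,X]\psi+\delta\ell^{-2}X\psi$. So (\ref{comm1}) and (\ref{rep2})
give $\Ex[\overline{Y(w)}J_w(fb)]=0$.

Take for $Y$ the $b$-component of (\ref{smeared}) with $g=\partial_if$, summed
over $i$. Its symbol tends to $J_w(fb)$ in mean square as $N\to\infty$. Hence
$J_w(fb)=0$ almost surely. Letting $f$ run through the $\phi_j$, and $b$ through a
basis, proves (\ref{harm}).
\end{proofof}

\begin{proofof}{Proposition \ref{prop:second}}
Let $X$ be a polynomial in $Z_\alpha=Z(\xi_\alpha)$, $1\le\alpha\le q$, and let
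$P$ be the corresponding commutative polynomial. Apply (\ref{double}) to
$H+\beta\gamma\bS^2$. Once $\theta$ exceeds the degree of $X$, the left side is
nonnegative.

Each $[S^a,X]$ is a polynomial, commutators of polynomials are $O(1/V)$, and
$\|S^a\|\le V/2$. Therefore $[X^*,[\bS^2,X]]=O(1)$, and
\[
\liminf\gamma^{-1}\ip\psi{[X^*,[H,X]]\psi}\ge0 .
\]

Expand the double commutator by the Leibniz rule. One type of term contains a
factor $[H,Z_\alpha]$ and a commutator of two collective spins. After division by
$\gamma$, such a term tends to zero by (\ref{comm1}), (\ref{rep2}) and
$J_w(\xi_\alpha)=0$. The other terms contain a factor
$[Z_{\alpha'},[H,Z_\alpha]]$. By (\ref{comm2}) and Lemma~\ref{lem:replace}, we
conclude that
\begin{equation}\label{hess}
\operatorname{Re}\,\Ex\sum_{\alpha,\alpha'}\overline{\partial_{\alpha'}P(z)}\,
\partial_\alpha P(z)\,B_w(\xi_{\alpha'},\xi_\alpha)\ge0 ,
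\end{equation}
where $z_\alpha=\int\xi_\alpha\cdot w$ and
\[
B_w(\xi',\xi)=\int\sum_i\partial_i\xi\cdot
\big\{\xi'\times(w\times\partial_iw)+w\times(\partial_i\xi'\times w)\big\}.
\]
The derivative of $\D(e^{s\xi\times}w)$ at $s=0$ is $2J_w(\xi)$, and
$B_w(\xi',\xi)$ is the derivative of $J_w(\xi)$ along $e^{s\xi'\times}w$. Since
$w$ is harmonic, $B_w(\xi,\xi)=Q_w(\xi\times w)$.

The $z_\alpha$ are bounded and $B_w$ is integrable, so (\ref{hess}) extends to all
$P\in C^1$. Take $P=R^{-1}e^{iRz_1}\Phi(z)$ with $\Phi$ a real polynomial, and let
$R\to\infty$. We get
\[
\Ex\big[\Phi(z)^2B_w(\xi_1,\xi_1)\big]\ge0 .
\]
Both $\Phi$ and $\xi_2,\dots,\xi_q$ are arbitrary. By the Stone--Weierstrass
theorem, $B_w(\xi_1,\xi_1)\ge0$ almost surely. This holds simultaneously for a
countable $C^1$-dense set of $\xi_1$. Approximation by Fej\'er means extends it to
all $\xi_1\in H^1\cap L^\infty$, so $w$ is stable.
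\end{proofof}

\begin{proofof}{Lemma \ref{lem:step}}
Let $\psi$ be a normalized highest weight eigenvector of spin $S$ and energy
$E(S)$. Put $A=M^1(\phi_j)+iM^2(\phi_j)$. Far enough along the sequence, we can
choose $j$ from a fixed finite set so that $p_0:=\|A\psi\|^2\ge c>0$, uniformly in
$S$ and $\psi$. If not, we would obtain a limit field with $w^1=w^2=0$ and
$|\bar w|\le1-2\rho$. This is impossible, since an $H^1$ function with values
$\pm1$ is constant.

The vector $A\psi$ has spin $S+1$. The vector $A^*\psi$ has $S^3=S-1$, and its
components have spins $S-1$, $S$ and $S+1$. Denote the squared norms of the first
and last components by $p_-$ and $p_+$. We have
\[
\|A^*\psi\|^2=p_0+O(1/V),\qquad \|S^+A^*\psi\|=\|[S^+,A^*]\psi\|=O(1).
\]
Since $S^-S^+\ge2S$ on the last two components, $p_+=O(1/S)$ and
$p_-=p_0+O(1/S)$.

Project $(H-E(S))A^*\psi=[H,A^*]\psi$ on spin $S-1$. By (\ref{bounds}),
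$\sqrt{p_-}\,D(S-1)\le C\ell^{-2}$, which is the first claim. By (\ref{double})
and (\ref{bounds}),
\[
p_-D(S-1)-(p_0+p_+)D(S)\le C\gamma ,
\]
which gives the second.
\end{proofof}

\section{Rigidity of Harmonic Maps}

In this section we prove Proposition~\ref{prop:rigid}. We use three regularity
theorems.
\begin{itemize}
\item A weakly harmonic $H^1$ map from a surface to a sphere is smooth
(H\'elein \cite{Helein}).
\item A weakly harmonic $H^1$ map from an open subset of $\R^r$ to a sphere that
is also stationary under compactly supported variations of the domain is smooth
outside a closed set of zero $(r-2)$-dimensional Hausdorff measure
(Evans \cite{Evans}).
\item Smooth solutions of analytic elliptic systems, in particular smooth
harmonic maps between these spaces, are real analytic (Morrey \cite{Morrey}).
\end{itemize}

We first extract two consequences of stability. Averaging over conformal vector
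fields is a standard device \cite{Leung}, and for smooth maps the conformality
(\ref{conf}) is known \cite{Chen}. We include the proof for $H^1$ maps. For a unit
vector $b$ and $|s|<1$, let
\[
\Gamma_{b,s}(w)=\frac{(t+s)b+\sqrt{1-s^2}\,(w-tb)}{1+st},\qquad t=b\cdot w .
\]
This is a conformal map of the sphere, with squared conformal factor
$(1-s^2)/(1+st)^2$. Its derivative at $s=0$ is $v_b=b-tw$.

\begin{lemma}\label{lem:conf}
If $w$ is harmonic and stable, and $W=|\nabla w|^2$, then
\begin{equation}\label{conf}
2\sum_i(b\cdot\partial_iw)\,\partial_iw=Wv_b\quad\text{almost everywhere, for every }b.
\end{equation}
Moreover, $\D(\Gamma_{b,s}\circ w)=\D(w)$.
\end{lemma}

\begin{proof}
We have $Q_w(v_b)=\int|\nabla t|^2+(2t^2-1)W$. The sum of these numbers over an
orthonormal basis is zero. By stability each $v_b$ lies in the kernel of $Q_w$.
For a tangent field $v$, use $w\cdot\partial_iv=-\partial_iw\cdot v$, and apply
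(\ref{EL}) to $tv$. The associated bilinear form becomes
\[
Q_w(v_b,v)=\int\Big(2\sum_i\partial_it\,\partial_iw-Wv_b\Big)\cdot v .
\]
The field in parentheses is pointwise orthogonal to $w$, so it vanishes. This is
(\ref{conf}). In particular, $|\nabla t|^2=\frac12W(1-t^2)$.

Now test (\ref{EL}) with $g(t)b$, where $g$ is smooth on $[-1,1]$. We obtain
\[
\int W\,\big[(1-t^2)g'(t)-2tg(t)\big]=0 .
\]
Every smooth function on $[-1,1]$ with integral zero has the form
$((1-t^2)g)'$. Apply this to $(1-s^2)/(1+st)^2-1$.
\end{proof}

\begin{proofof}{Proposition \ref{prop:rigid}}
\emph{Part (a).} Regard $w$ as a map on a two-dimensional torus, adding a dummy
variable if $r=1$. It is analytic and even in each variable. Its Hopf
differential
\[
|\partial_1w|^2-|\partial_2w|^2-2i\,\partial_1w\cdot\partial_2w
\]
is holomorphic, hence constant. It vanishes at the origin by evenness. On the
line $u_1=0$ we have $\partial_1w=0$, and therefore also $\partial_2w=0$. So $w$
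has the Cauchy data of a constant map, and is constant by analyticity.

\emph{Parts (b) and (c) for tori.} The Poincar\'e inequality reads
$\D(w)\ge4\pi^2(1-|\bar w|^2)$. Helices of constant latitude attain equality.
Thus a minimizer for $\E(\mu)$ has $|\bar w|=\mu$, and $w-\bar w$ lies in the
first eigenspace of the Laplacian. If $w$ is harmonic, then
$(4\pi^2-W)w=4\pi^2\bar w$. For $\mu>0$ this makes $w$ parallel to $\bar w$, hence
constant, which is impossible.

For $\mu=0$, write $w=\operatorname{Re}\sum_iC_ie^{2\pi iu_i}$, summed over the
directions with $a_i=1$. The identity $|w|^2=1$ gives $C_i\cdot C_i=0$, and
$C_i\cdot C_j=C_i\cdot\overline{C_j}=0$ for $i\ne j$. The real and imaginary parts
of the nonzero $C_i$ therefore span mutually orthogonal planes in $\R^3$. There
can be only one such plane. Its unit normal $b$ is a tangent field with
$Q_w(b)=-4\pi^2$, so $w$ is unstable.

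\emph{Part (b) for boxes.} The argument is a finite version of the translation
method of Casten and Holland \cite{CH} and Matano \cite{Matano}. It needs no
regularity. Suppose that the set $\mathcal M$ of harmonic minimizers for $\E(\mu)$
is nonempty. It is weakly compact in $H^1$, because (\ref{harm}) passes to weak
limits. Define
\[
L_i(w)=\max\{L\le a_i:\ \partial_iw=0\text{ a.e.\ on }\Omega\cap\{u_i<L\}\}.
\]
These functionals are weakly upper semicontinuous, so we can choose
$w\in\mathcal M$ maximizing $\sum_iL_i$.

We may assume that $|\bar w|<\mu$. Indeed, suppose that $|\bar w|=\mu$, and put
$b=\bar w/\mu$. If a tangent field $v$ has $b\cdot\bar v\ne0$, then one of the
variations $\pm v$ decreases $|\bar w|$. Hence $Q_w(v)\ge0$. Since
$b\cdot\overline{v_b}=\int(1-t^2)>0$, such fields are dense, and $w$ is stable. By
Lemma~\ref{lem:conf}, for small $s<0$ the map $\Gamma_{b,s}\circ w$ is a minimizer
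whose mean is shorter than $\mu$. It has the same $L_i$. It is also harmonic,
since the constraint is inactive.

As $w$ is not constant, $L_i(w)<a_i$ for some $i$. Let $w_\tau$ be the restriction
to $\Omega$ of $w(\cdot+\tau e_i)$. Evenness gives
\[
\D(w_\tau)+\D(w_{-\tau})=2\D(w).
\]
Choose $\tau_0<a_i/2$ so small that $|\overline{w_\tau}|<\mu$ for $|\tau|<\tau_0$.
Both terms on the left are then at least $\D(w)$. So every such $w_\tau$ is a
minimizer with inactive constraint, and belongs to $\mathcal M$.

Let $\xi\in C^1(\overline\Omega,\R^3)$ vanish for $u_i\ge2\tau_0$. Equation
(\ref{harm}) for $w_\tau$ says that
\[
\int_{\Omega\cap\{u_i>\tau\}}\sum_j\partial_j\xi\cdot(w\times\partial_jw)=0,
\qquad0\le\tau<\tau_0 .
\]
Multiply by $g'(\tau)$, where $g'\in C_c^\infty(0,\tau_0)$ and $g(0)=0$, and
integrate over $\tau$. Subtract the result from $J_w(g(u_i)\xi)=0$. This leaves
\[
\int g'(u_i)\,\xi\cdot(w\times\partial_iw)=0 .
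\]
Therefore $\partial_iw=0$ on $\{u_i<\tau_0\}$. For $0<\tau<\tau_0$, the map
$w_{-\tau}\in\mathcal M$ consequently has a larger $L_i$ than $w$, and no smaller
$L_j$. This contradicts maximality.

\emph{Part (c) for boxes.} By (a) we may take $r=3$. Let $w$ be a harmonic and
stable minimizer for $\E(0)$. We first check that it is stationary. By averaging
over reflections, it suffices to consider flows $\Phi_\tau$ on $\T$ that commute
with the reflections.

Since $w$ is not parallel to a fixed axis, there are smooth $\xi_1,\xi_2,\xi_3$
such that the vectors $\int\xi_k\times w$ span $\R^3$. Put
\[
w_{s,\tau}=\exp\Big(\sum_ks_k\,\xi_k\times\Big)(w\circ\Phi_\tau).
\]
A change of variables shows that its mean and energy are smooth in $(s,\tau)$. By
the implicit function theorem, the mean vanishes along a smooth curve
$s=s(\tau)$ through the origin. The $s$-derivatives of the energy vanish at the
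origin, because $w$ is harmonic. By minimality the $\tau$-derivative vanishes
there too.

By the theorems of Evans and Morrey, $w$ is analytic outside a closed subset of
$\T$ of zero length. The regular set is connected and meets the line
$u_2=u_3=0$. Near such a point, let $\zeta$ be a stereographic coordinate of $w$
that vanishes at the point. It is even in $u_2$ and $u_3$, and (\ref{conf}) gives
\[
(\partial_1\zeta)^2+(\partial_2\zeta)^2+(\partial_3\zeta)^2=0 .
\]
On the line the last two terms vanish, so $\zeta=0$ there. On the plane $u_3=0$
the last term vanishes. If $\zeta$ were not identically zero on this plane, it
would have a leading term $u_2^kg(u_1)$ with $k\ge1$ and $g\not\equiv0$. The
equation would then contain the uncancelled term $k^2u_2^{2k-2}g^2$. So $\zeta=0$
on the plane. The same expansion in $u_3$ shows that $\zeta=0$ near the point.
Hence $w$ is constant, contradicting $\bar w=0$.
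\end{proofof}

\section{Conclusion}

We have proved ferromagnetic ordering of all energy levels for the spin-1/2
Heisenberg model on large rectangles, and on flat or elongated boxes in every
dimension. On three-dimensional boxes and on all tori, we have proved it with a
bounded number of exceptions at the lowest spins. The hexagon shows that
exceptions do occur on tori.

We have not proved (\ref{foel}) for every box. The remaining cases are finitely
many rectangles, the spins $S<S_*$ on three-dimensional boxes with
$\ell_1<K\ell_3$, and the spins $S=o(V)$ on such boxes for $d\ge4$. In the cube we
expect the classical minimizer of zero mean to be a harmonic map with a point
defect. If so, the order of the lowest few levels is decided at the scale
$1/(V\ell^2)$, where our estimates are accurate only up to constants.

\end{document}
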